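\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gibbs}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{On infinite-step replica symmetry breaking in long-range spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the one-dimensional Ising spin glass with coupling variances $|x-y|^{-\rho}$, $1<\rho<2$, has infinitely many levels of replica symmetry breaking at zero temperature, with or without a Gaussian random field. In particular, for each $k$, its overlap distribution is not of $k$-step form at low enough temperature. This carries a theorem of Auffinger--Chen--Zeng outside mean field theory. As an application, we show that the local fields have an Efros--Shklovskii pseudogap.
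\end{abstract}

\maketitle

\section{Introduction}

Fix $1<\rho<2$ and $h\geq0$, and place an Ising spin at each site of the ring $\mathbb{Z}/N\mathbb{Z}$, $N\geq 4$. The Hamiltonian of Kotliar, Anderson and Stein \cite{KAS} is
\begin{equation}\label{eq:ham}
H_N(\sigma)=\sum_{x<y}J_{xy}\sigma_x\sigma_y+\sum_xJ_x\sigma_x,
\end{equation}
where the coefficients are independent centered Gaussian variables with
\[
\E J_{xy}^2=d(x,y)^{-\rho},\qquad \E J_x^2=h^2,
\]
and $d$ is the distance on the ring. The variances at a site are summable, so nothing is rescaled with $N$. Write $\gibbs{\cdot}$ for the average over independent replicas $\sigma^1,\sigma^2,\ldots$ drawn from the Gibbs measure $Z_N^{-1}e^{\beta H_N}$, and write $\P$ for the joint law of the disorder and the replicas. We study the overlap
\[
R=\frac1N\sum_x\tau_x,\qquad \tau_x=\sigma^1_x\sigma^2_x.
\]
Throughout, $\zeta_\beta$ denotes any limit point, as $N\to\infty$, of the law of $|R|$ under $\P$. Replica symmetry breaking is said to be of $k$-step form if $\zeta_\beta$ has $k+1$ points in its support.

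For generic mean field models, the overlap distribution is the Parisi measure, and it governs the whole Gibbs measure. The pure states form an ultrametric tree \cite{PanchUlt}. The spins and local fields are described by diffusions that branch along this tree, as predicted by M\'ezard--Virasoro \cite{MV} and worked out by Auffinger--Jagannath \cite{AJ}. The levels of the tree are the points in the support of the Parisi measure, and the distinctive prediction of Parisi \cite{Parisi} is that there are infinitely many of them. Auffinger, Chen and Zeng \cite{ACZ} proved this at zero temperature for all mixed $p$-spin models, and deduced that the number of levels diverges as $\beta\to\infty$. For the Sherrington--Kirkpatrick model in zero field, the support is now known to be an interval \cite{Lopatto,Chen}. These proofs analyze the Parisi variational formula.

Whether such a hierarchy exists when the interaction decays with distance has been disputed since the droplet theory \cite{FH}, and the model \eqref{eq:ham} is the standard testing ground. No formula for its free energy is known. Its critical behavior in zero field is believed to be of mean field type only for $\rho<4/3$. Very recently, Franz \cite{Franz} proved that it orders at low temperature, and Franz, Parisi and Ricci-Tersenghi \cite{FPR} proved, for all $1<\rho<2$, that $|R|$ does not concentrate at low temperature. Thus there is at least one step of replica symmetry breaking. The authors of \cite{FPR} point out that they cannot distinguish one-step breaking from continuous breaking.

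The purpose of this paper is to exclude one-step breaking, and $k$-step breaking for every $k$, in the whole range $1<\rho<2$. To our knowledge, this is the first proof of infinite-step replica symmetry breaking in a finite-dimensional spin glass with independent centered couplings.

\subsection{Main results}
Constants $c,C>0$ may depend on $\rho$ and $h$, and may change from line to line. They never depend on $N$ or $\beta$. We use one result from the recent literature. For an interval $B$ of the ring, let $R_B=|B|^{-1}\sum_{x\in B}\tau_x$, and put
\[
\alpha=1-\rho/2>0.
\]

\begin{prop}[Overlap locking; {\cite[Eq.~(14)]{Franz}}, see also {\cite[Section 4]{FPR}}]\label{prop:lock}
For every $\beta>0$, $N\geq4$ and interval $B$,
\[
\beta\,\E\gibbs{(R_B-R)^2}\leq C|B|^{-\alpha}.
\]
\end{prop}

The couplings in \cite{Franz} carry a constant prefactor, which is absorbed in $\beta$. Taking $|B|=1$ and using translation invariance gives
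\begin{equation}\label{eq:order}
\beta\,\E\gibbs{1-R^2}\leq C.
\end{equation}
Thus $\zeta_\beta$ concentrates at $1$ as $\beta\to\infty$. As in mean field theory, the order parameter at zero temperature is obtained from the rescaled measure $\beta\zeta_\beta$ on $[0,1)$. Our main result says that its mass diverges near $1$.

\begin{thm}\label{thm:main}
Let $1<\rho<2$ and $h\geq0$. There are $c,C>0$ such that, for all $0<\delta\leq1/2$ and $\beta\geq\delta^{-C}$,
\[
c\log(1/\delta)-C\;\leq\;\beta\,\zeta_\beta([0,1-\delta])\;\leq\;C\delta^{-1+c}.
\]
\end{thm}

Let $\log^*\beta$ be the number of logarithms needed to bring $\beta$ below $1$.

\begin{cor}[Infinite-step replica symmetry breaking]\label{cor:levels}
We have the following.
\begin{enumerate}
\item Let $\gamma$ be any vague limit point of $\beta\zeta_\beta$ on $[0,1)$ as $\beta\to\infty$. Then $\gamma$ is locally finite and has infinite mass. Its support is infinite and accumulates at $1$.
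\item The support of $\zeta_\beta$ has at least $\log^*\beta-C$ points. In particular, for each $k$, replica symmetry breaking is not of $k$-step form once $\beta$ is large.
\end{enumerate}
\end{cor}

The proof sets two facts against each other. The first is that pairs of replicas that are very close to each other contribute almost nothing to \eqref{eq:order}.

\begin{thm}\label{thm:noatom}
There are $c,C>0$ such that, for all $0<\delta\leq1/2$ and $\beta,N\geq\delta^{-C}$,
\[
\beta\,\E\gibbs{(1-R^2)\one\{|R|\geq1-\delta\}}\leq C\delta^c.
\]
\end{thm}

The second is that the remaining pairs control how fast the law of a local field can decay near zero. If their probability is $y/\beta$, then lowering the local field of a spin to zero costs a factor of at most $e^{Cy}$. A spin with zero local field flips freely, and so produces close pairs. By Theorem \ref{thm:noatom}, $y$ must therefore be large. This argument, given in Section \ref{sec:main}, takes the place of the analysis of the Parisi functional in \cite{ACZ}.

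\begin{rem}
Theorem \ref{thm:noatom} comes from Proposition \ref{prop:marks} below, which says that two replicas rarely differ in only a few places of a window. A statement of this kind is the main step of \cite{FPR}. The scheme that we follow in Section \ref{sec:noatom} is theirs: marked pairs of spins, two bounds on a three-replica count, shifts of the couplings that depend on the configuration, and an induction on an exponent. We give a complete proof of the version that we need, which is uniform in the temperature. The log-concavity used in Section \ref{sec:gauss} is a tool of much recent work; see, e.g., \cite{BM,Franz}.
\end{rem}

\begin{rem}
We do not prove that $\zeta_\beta$ has infinite support at a fixed positive temperature, or that the support of $\gamma$ is an interval. We also do not prove ultrametricity, and we obtain nothing for the nearest-neighbor model.
\end{rem}

We close with an application to the local fields. Let
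\[
L_x=\sigma^1_x\Big(J_x+\sum_{y\neq x}J_{xy}\sigma_y^1\Big),
\]
so that reversing the spin at $x$ lowers $H_N(\sigma^1)$ by $2L_x$. Stability arguments going back to Efros and Shklovskii \cite{ES} (see \cite{MW}) suggest that long-range interactions force the density of $L_x$ to vanish at the origin.

\begin{thm}[Pseudogap]\label{thm:gap}
There are $c,C>0$ such that, for all $0<\delta\leq1/2$ and $\beta\geq\delta^{-C}$,
\[
\limsup_{N\to\infty}\P(L_x\leq\delta)\leq C\delta^{1+c}.
\]
Moreover, $q_*=\max\supp\zeta_\beta$ satisfies $1-q_*\leq C\beta^{-1-c}$.
\end{thm}

\section{Gaussian estimates for the long-range model}\label{sec:gauss}

We index the terms of \eqref{eq:ham} by sets $e$, which are the pairs of sites and, if $h>0$, the single sites. Put $v_e=\E J_e^2$, $\sigma_e=\prod_{x\in e}\sigma_x$ and $\tau_e=\sigma^1_e\sigma^2_e$. The Gibbs measure with coefficients $J=(J_e)$ is denoted by $G_J$.

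\subsection{The disorder seen from a replica}
Gaussian integration by parts gives
\begin{equation}\label{eq:ibp1}
\E\gibbs{J_e\sigma^1_e}=\beta v_e\,\E\gibbs{1-\tau_e}.
\end{equation}
If $f(\sigma^1,\sigma^2)$ vanishes unless $\sigma^1_e=\sigma^2_e$, it also gives
\begin{equation}\label{eq:ibp2}
\E\gibbs{J_e\sigma^1_ef}=\beta v_e\,\E\gibbs{f\,\sigma^1_e(\sigma_e^1+\sigma_e^2-2\sigma_e^3)}=4\beta v_e\,\E\gibbs{f\,\one\{\sigma^3_e\neq\sigma^1_e\}}.
\end{equation}
There is a constant $\chi=\chi(\rho,h)$ such that
\begin{equation}\label{eq:chi}
\beta\,\E\gibbs{1-\tau_e}\leq\chi\qquad\text{for all }e.
\end{equation}
For a pair, this follows from $1-\tau_x\tau_y\leq(\tau_x-R)^2+(\tau_y-R)^2$ and Proposition \ref{prop:lock}. For a single site, the left side of \eqref{eq:ibp1} is at most $h$, so the left side of \eqref{eq:chi} is at most $1/h$.

\begin{lem}\label{lem:BL}
Let $K_e=J_e\sigma^1_e$. For every Lipschitz function $f$ and every real vector $u$,
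\[
\Var_\P f(K)\leq\sum_ev_e\,\E\gibbs{(\partial_ef(K))^2},\qquad
\E\gibbs{e^{\sum_eu_eK_e}}\leq\exp\Big(\sum_eu_e\E\gibbs{K_e}+\frac12\sum_eu_e^2v_e\Big).
\]
\end{lem}

\begin{proof}
For each $\sigma$, the map $(J_e)\mapsto(J_e\sigma_e)$ preserves both the law of the disorder and the partition function. Hence $K$ has density proportional to
\[
\exp\Big(-\sum_e\frac{K_e^2}{2v_e}+\beta\sum_eK_e-\log Z_N(K)\Big).
\]
Since $\log Z_N$ is convex, the Hessian of the potential is at least $\mathrm{diag}(1/v_e)$. The first bound is then the Brascamp--Lieb inequality \cite{BL}. Exponential tilts of this density have the same Hessian, so the second derivative of $s\mapsto\log\E\langle e^{s\sum u_eK_e}\rangle$ is at most $\sum u_e^2v_e$. This gives the second bound.
\end{proof}

\subsection{Shifting the couplings}
We will use the Cameron--Martin formula
\begin{equation}\label{eq:CM}
\E F(J+u)=\E\Big[F(J)\exp\Big(\sum_e\frac{u_eJ_e}{v_e}-\sum_e\frac{u_e^2}{2v_e}\Big)\Big].
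\end{equation}
For weights $w_e\geq0$, write $w\sigma$ for the vector $(w_e\sigma_e)$, and let
\[
\cN_w(J)=\sum_\sigma G_{J+w\sigma}(\sigma).
\]
Informally, this counts the configurations that become likely when the couplings are shifted by $w$ in their favor.

\begin{lem}\label{lem:count}
We have the following.
\begin{enumerate}
\item $\E\,\cN_w(J)\leq\exp(\chi\sum_ew_e)$.
\item Let $S$ be a set of sites, and let $u$ be supported on pairs in $S$, with $\sum_y|u_{xy}|\leq\kappa$ for all $x$. Let $w$ equal $2\kappa/|S|$ on every pair in $S$ and vanish elsewhere. Then $G_{J+u}(\sigma)\leq G_{J+w\sigma}(\sigma)$ for all $J$ and $\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:CM}, $\E\,\cN_w(J)=\E\langle\exp(\sum w_eK_e/v_e-\sum w_e^2/2v_e)\rangle$. The first claim now follows from Lemma \ref{lem:BL}, \eqref{eq:ibp1} and \eqref{eq:chi}.

For a set of sites $A$, let $\partial A$ consist of those $e$ with $|e\cap A|=1$. Then
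\[
\frac1{G_J(\sigma)}=\sum_A\exp\Big(-2\beta\sum_{e\in\partial A}J_e\sigma_e\Big).
\]
With $p=\min(|S\cap A|,|S\setminus A|)$, we have
\[
\sum_{e\in\partial A}|u_e|\leq p\kappa\leq\frac{2\kappa}{|S|}\,p(|S|-p)=\sum_{e\in\partial A}w_e.
\]
Comparing the sums over $A$ term by term proves the second claim.
\end{proof}

\section{Proof of Theorem \ref{thm:noatom}}\label{sec:noatom}

\subsection{Preliminaries}
Let $k\geq1$, and assume that $N\geq4k$ and $\beta\geq k^3$. Split the window $B=\{1,\ldots,2k\}$ into the \emph{dimers} $e_i=\{2i-1,2i\}$, $1\leq i\leq k$. Put $s_i=\sigma_{e_i}$ and $g_i=J_{e_i}$, so that the $g_i$ are standard Gaussian variables. For two replicas, let
\[
D^{ab}=\{i\leq k:s_i^a\neq s_i^b\},\qquad D=D^{12}.
\]
Following \cite{FPR}, we call the elements of $D$ \emph{marks}. By \eqref{eq:chi}, $\beta\P(i\in D)\leq\chi$. Define
\[
a(k,m)=\frac\beta k\,\E\gibbs{|D|\,\one\{|D|\leq m\}}\leq\chi.
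\]

\begin{prop}\label{prop:marks}
For every $\theta<1$ there are $c,C>0$ such that $a(k,k^\theta)\leq Ck^{-c}$ whenever $N\geq4k$ and $\beta\geq k^3$.
\end{prop}

The claim is trivial for $\theta<0$. Suppose that it holds for some $\theta<1$ for which
\[
\bar\theta=2\alpha+(\rho-1)\theta
\]
is positive. We will prove it for every $\theta_1\in(0,\bar\theta)$. Choose $\theta_2\in(\theta_1,\bar\theta)$ with $\eta=\bar\theta-\theta_2\leq\alpha$, and put
\[
m_1=k^{\theta_1},\qquad m_2=k^{\theta_2}.
\]
Note that $\theta_2<1$. In this section constants may depend on these exponents, and we may assume that $k$ is large.

For three replicas, let $O_a$ be the set of $i\leq k$ at which $s_i^a$ differs from both of the other two values, and let $O=O_1\cup O_2\cup O_3$. Thus $D^{12}=O_1\cup O_2$, and so on. We will bound
\[
\cT=\beta^2\,\E\gibbs{|O_1|\,|O_2|\,\one\{|O|\leq m_2\}}
\]
from below and from above.

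The next lemma, proved in Appendix \ref{app:one}, removes the factor $\beta$ from the probability of a mark. Let $G^{i,u}_J(\sigma)$ be the Gibbs probability of $\sigma$ after $g_i$ is replaced by $g_i+us_i(\sigma)$. Observe that $\sum_\sigma G_J^{i,u}(\sigma)\leq2$.

\begin{lem}\label{lem:one}
Suppose that $F(\sigma^1,\sigma^2,J)\geq0$ does not depend on $g_i$ and vanishes unless $i\in D$. Then, for $0<u\leq1$,
\[
\beta\,\E\gibbs{F}\leq\frac Cu\,\E\sum_{\sigma^1,\sigma^2}F(\sigma^1,\sigma^2,J)\,G_J^{i,u}(\sigma^1)\,G_J^{i,u}(\sigma^2).
\]
\end{lem}

In particular, if $F(J)\geq0$ does not depend on $g_i$, then
\begin{equation}\label{eq:mark}
\beta\,\E\big[F(J)\gibbs{\one\{i\in D\}}\big]\leq C\,\E F(J).
\end{equation}
Now let $f(\sigma^1,\sigma^2)$ be an indicator that vanishes unless $i\in D$, and let $j\neq i$. Apply \eqref{eq:ibp2} to $e_j$ and $f\one\{j\notin D\}$, and then use the Cauchy--Schwarz inequality and \eqref{eq:mark}. This yields
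\begin{equation}\label{eq:third}
\beta^2\,\E\gibbs{f\,\one\{j\in O_3\}}\leq\beta\,\E\gibbs{|g_j|f}\leq C\big(\beta\,\E\gibbs f\big)^{1/2}.
\end{equation}

\subsection{Lower bound for three replicas}
For $s\in\{\pm1\}^k$, let
\[
E(s)=\frac1\beta\log\sum_{\sigma:\,s(\sigma)=s}e^{\beta H_N(\sigma)}=\Phi(s)+\sum_ig_is_i,
\]
where $\Phi$ does not depend on $g_1,\ldots,g_k$. The Gibbs probability of $s$ is proportional to $e^{\beta E(s)}$. Let $E^*=\max E$ and
\[
\cL(u)=\{s:E(s)\geq E^*-u\},
\]
and let $W(u)$ be the set of coordinates that are not constant on $\cL(u)$.

For $i\neq j$, the values of $(s_i,s_j)$ divide $\{\pm1\}^k$ into four \emph{sectors}. Let $A_{ij}(u)$ be the event that $\cL(u)$ meets at least three of them. Among any three sectors, two differ only in $s_i$ and two differ only in $s_j$. Given all other couplings, the requirement that the maxima of $E$ over these three sectors be within $u$ of each other confines each of $g_i,g_j$ to an interval of length $u$. Hence
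\begin{equation}\label{eq:two-knobs}
\P(A_{ij}(u))\leq Cu^2.
\end{equation}
Set $\eps=\sqrt{m_1m_2}/k\in[1/k,1]$ and
\[
\cG=\big\{|W(4\eps)|\leq m_2,\ \max_i|g_i|\leq1/\eps\big\}.
\]
On $A_{ij}(\eps)$, a small change of $g_i$ and $g_j$ gives three sectors equal weight. This leads to the following lemma, proved in Appendix \ref{app:two}.

\begin{lem}\label{lem:two}
For $i\neq j$,
\[
\P(A_{ij}(\eps)\cap\cG)\leq C\eps^2\beta^2\,\P(i\in O_1,\ j\in O_2,\ |O|\leq m_2).
\]
\end{lem}

\begin{lem}\label{lem:lower}
If $a=a(k,m_1)\geq(m_1/m_2)^{1/4}$, then $\cT\geq ck^2a^2$.
\end{lem}

\begin{proof}
Let $A_i$ be the event that $\cL(\eps)$ contains two points that differ at $i$ and in at most $m_1$ coordinates in all. Let $\nu=\sum_i\one_{A_i}$. We apply Lemma \ref{lem:one} with $u=\eps/4$. The total $G_J^{i,u}$-weight of the configurations with a given $s\notin\cL(\eps)$ is at most $e^{-\beta\eps/2}$, and $\beta\eps\geq k^2$. Therefore
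\[
\beta\,\P(i\in D,\ |D|\leq m_1)\leq\frac C\eps\big(\P(A_i)+2^ke^{-k^2/2}\big).
\]
Summing over $i$ gives $\E\nu\geq c\,\eps ka$. By the assumption on $a$,
\begin{equation}\label{eq:many}
\eps ka\geq m_1(m_2/m_1)^{1/4},
\end{equation}
which is much larger than $m_1$.

Suppose that $A_i$ holds, with witnesses $s,s'$, and let $u\geq\eps$. If $j\in W(u)$ and $s_j=s'_j$, then $A_{ij}(u)$ holds. Consequently,
\begin{equation}\label{eq:pairs}
\sum_{i\neq j}\one_{A_{ij}(u)}\geq\nu\,(|W(u)|-m_1).
\end{equation}
Taking $u=4\eps$ and using \eqref{eq:two-knobs}, we find that
\[
\E\big[\nu\,\one\{|W(4\eps)|>m_2\}\big]\leq\frac{C\eps^2k^2}{m_2-m_1}\leq Cm_1.
\]
Since $\eps$ is a negative power of $k$, we also have $k\,\P(\max_i|g_i|>1/\eps)\leq1$. In view of \eqref{eq:many}, it follows that $\bar\nu=\E[\nu\one_\cG]$ satisfies $\bar\nu\geq c\,\eps ka\geq2m_1$.

Now take $u=\eps$ in \eqref{eq:pairs}. Since $|W(\eps)|\geq\nu$, Jensen's inequality gives
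\[
\sum_{i\neq j}\P(A_{ij}(\eps)\cap\cG)\geq\bar\nu(\bar\nu-m_1)\geq c\,\eps^2k^2a^2.
\]
By Lemma \ref{lem:two}, the left side is at most $C\eps^2\cT$.
\end{proof}

\subsection{Upper bound for three replicas}
The long-range couplings enter here. Let $\ell=\lceil k^{\rho-1}\rceil$ and $r=\ell^\theta$. Divide $\{1,\ldots,k\}$ into consecutive \emph{tiles} of $\ell$ indices, the last of which may be incomplete. A tile is \emph{rich} for a set if it is complete and contains more than $r/2$ elements of that set. A set with at most $m_2$ elements has at most $M=2m_2/r$ rich tiles, and
\begin{equation}\label{eq:M}
M\leq Ck^{2\alpha-\eta},\qquad M\ell\leq Ck^{1-\eta}.
\end{equation}

If $|D|\leq m_2$, let $X$ be the set of marks that lie in tiles rich for $D$. Otherwise let $X=\emptyset$. Write $n=|X|$. Let $\cE$ be the set of pairs $\{x,y\}$ such that $\tau_x=\tau_y$ and $x,y$ belong to two different dimers indexed by $X$. A marked dimer has one site with $\tau=1$ and one with $\tau=-1$. Hence $\cE$ is the edge set of two disjoint complete graphs on $n$ vertices.

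Every pair in $B$ has $v_e\geq t:=(2k)^{-\rho}$. Put
\[
Y_e=\frac{\sqrt t\,J_e}{v_e},\qquad \Xi=\sum_{e\in\cE}Y_e\sigma_e^1,\qquad\lambda=k^{\alpha-\eta/4}.
\]
If the replicas were fixed in advance, $\Xi$ would be a centered Gaussian variable with variance at most $n^2$. The next lemma limits how much larger it can be for Gibbs samples.

\begin{lem}\label{lem:decouple}
For every $i\leq k$, $\beta\,\P(i\in D,\ \Xi>\lambda n)\leq Ce^{-\lambda^2/8}$.
\end{lem}

\begin{proof}
The event forces $n\geq2$, and $\Xi$ does not involve $g_i$. Write $\tilde G_J=G_J^{i,1}$. By Lemma \ref{lem:one}, it suffices to bound
\[
\sum_S\Sigma_S,\qquad\Sigma_S=\E\sum_{\sigma^1,\sigma^2}\one\{\Xi>\lambda n\}\,\tilde G_J(\sigma^1)\tilde G_J(\sigma^2),
\]
where $\Sigma_S$ is restricted to those pairs of configurations for which $|D|\leq m_2$, $n\geq 2$, and $S$ is the set of sites covered by the rich tiles. There are at most $(k+1)^M$ sets $S$, and each has $|S|\leq2M\ell$.

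Fix $S$. Let $\kappa=\lambda\sqrt t$, and let $w$ equal $2\kappa/|S|$ on the pairs in $S$ and vanish elsewhere. For $p=1,2$, let $\cN_p=\cN_{w^{(p)}}$, where $w^{(p)}$ is obtained from $pw$ by adding $1$ to the weight of $e_i$. By Lemma \ref{lem:count}(1) and \eqref{eq:M},
\[
\E\,\cN_p(J)\leq e^{\Delta},\qquad \Delta=\chi(4\kappa M\ell+1)\leq C(1+\lambda k^{\alpha-\eta}).
\]
Since $\sum_\sigma\tilde G_J(\sigma)\leq2$, Markov's inequality shows that the event $\{\cN_2(J)>e^{\lambda^2/4}\}$ contributes at most $4e^{\Delta-\lambda^2/4}$ to $\Sigma_S$.

On the complement of this event, consider one pair $(\sigma^1,\sigma^2)$ and the shift
\[
u_e=\frac\kappa n\,\sigma_e^1\,\one\{e\in\cE\}.
\]
It satisfies $\sum_eu_eJ_e/v_e=\lambda\Xi/n$, $\sum_eu_e^2/v_e\leq\lambda^2$ and $\sum_y|u_{xy}|\leq\kappa$. Bound $\one\{\Xi>\lambda n\}$ by $e^{\lambda\Xi/n-\lambda^2}$. By \eqref{eq:CM}, the contribution of this pair is at most
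\[
e^{-\lambda^2/2}\,\E\Big[\tilde G_{J+u}(\sigma^1)\,\tilde G_{J+u}(\sigma^2)\,\one\{\cN_2(J+u)\leq e^{\lambda^2/4}\}\Big].
\]
Lemma \ref{lem:count}(2), applied to $u$ and then to $-u$, gives
\[
\tilde G_{J+u}(\sigma)\leq G_{J+w^{(1)}\sigma}(\sigma)\quad\text{for all }\sigma,\qquad\qquad\cN_1(J)\leq\cN_2(J+u).
\]
These bounds remove the dependence on $u$, so we can sum over the pairs. The sum is at most
\[
e^{-\lambda^2/2}\,\E\big[\cN_1(J)^2\,\one\{\cN_1(J)\leq e^{\lambda^2/4}\}\big]\leq e^{\Delta-\lambda^2/4}.
\]
Altogether, $\sum_S\Sigma_S\leq5\exp(M\log(k+1)+\Delta-\lambda^2/4)$. Since $\lambda^2=k^{2\alpha-\eta/2}$, both $M\log(k+1)$ and $\Delta$ are $o(\lambda^2)$.
\end{proof}

\begin{lem}\label{lem:upper}
We have $\cT\leq Ck^{2-c}$.
\end{lem}

\begin{proof}
We first treat the marks in $X$. Let $\bar Y$ be the sum of $|Y_e|$ over the pairs in $B$ that are not dimers. Then $\E\bar Y^2\leq Ck^4$ and
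\[
\Xi\leq\lambda|D|+\bar Y\sum_{i\leq k}\one\{i\in D,\ \Xi>\lambda n\}.
\]
The Cauchy--Schwarz inequality, \eqref{eq:mark} and Lemma \ref{lem:decouple} give
\[
\beta\,\E\gibbs\Xi\leq\chi\lambda k+Ck^3e^{-\lambda^2/16}\leq C\lambda k.
\]
On the other hand, by \eqref{eq:ibp2},
\[
\E\gibbs\Xi=4\beta\sqrt t\;\E\gibbs{\#\{e\in\cE:\sigma^3_e\neq\sigma^1_e\}}.
\]
Let $i\in O_1\cap X$ and $j\in O_2\cap X$. Two elements $e,e'$ of $\cE$ join the dimers $e_i$ and $e_j$, and $\sigma_e\sigma_{e'}=s_is_j$. Since $s^3_is^3_j\neq s^1_is^1_j$, exactly one of $e,e'$ is counted in the last display. Therefore
\begin{equation}\label{eq:rich}
\beta^2\,\E\gibbs{|O_1\cap X|\,|O_2\cap X|}\leq C\lambda k/\sqrt t\leq Ck^{2-\eta/4}.
\end{equation}

By the symmetry between the first two replicas, it remains to count the pairs $(i,j)$ with $i\in O_1\setminus X$ and $j\in O_2$, on the event $|O|\leq m_2$. Let $I$ be the tile containing $i$. It is not rich for $D^{12}$, and $D^{13}\subset D^{12}\cup D^{23}$. Hence one of the following holds:
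\begin{enumerate}
\item[(a)] $I$ is incomplete, or $|D^{13}\cap I|\leq r$;
\item[(b)] $I$ is rich for $D^{23}$.
\end{enumerate}

Let $f_i(\sigma^1,\sigma^3)$ be the indicator that $i\in D^{13}$ and (a) holds. By translation invariance and the induction hypothesis at scale $\ell$,
\[
\sum_i\beta\,\E\gibbs{f_i}\leq k\,a(\ell,\ell^\theta)+\chi\ell\leq Ck^{1-c}.
\]
Using \eqref{eq:third} with the replicas relabeled, we see that case (a) contributes at most
\[
Ck\sum_i\big(\beta\,\E\gibbs{f_i}\big)^{1/2}\leq Ck^{2-c/2}.
\]

Let $f_{ij}(\sigma^2,\sigma^3)$ be the indicator that $j\in D^{23}$, $|D^{23}|\leq m_2$ and (b) holds. Then $\sum_{i,j}f_{ij}\leq M\ell\,|D^{23}|$. Since $i\in O_1$, we may again use \eqref{eq:third}, with $i$ and $j$ exchanged. By \eqref{eq:M}, case (b) contributes at most
\[
C\sum_{i\neq j}\big(\beta\,\E\gibbs{f_{ij}}\big)^{1/2}\leq Ck(M\ell k)^{1/2}\leq Ck^{2-\eta/2}.
\]
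Together with \eqref{eq:rich}, these bounds prove the lemma.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:marks}}]
Lemmas \ref{lem:lower} and \ref{lem:upper} show that $a(k,k^{\theta_1})\leq Ck^{-c}$, which completes the induction step. The exponents for which the proposition holds form a half-line, whose endpoint $\theta^*$ is nonnegative. If $\theta^*<1$, then
\[
2\alpha+(\rho-1)\theta^*-\theta^*=(2-\rho)(1-\theta^*)>0.
\]
Applying the induction step to some $\theta$ slightly below $\theta^*$ then gives a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:noatom}}]
Let $U=\{|R|\geq1-\delta\}$. Fix $\theta\in(\rho/2,1)$ and let $k=\lfloor(2\delta)^{-1/(1-\theta)}\rfloor$, so that $\delta\leq k^{\theta-1}/2$. The conditions $N\geq4k$ and $\beta\geq k^3$ hold if the exponent $C$ in the statement is large enough.

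A marked dimer contributes zero to $R_B$, so $|R_B|\leq1-|D|/k$. On $U\cap\{|D|>k^\theta\}$ we thus have $|R_B-R|\geq|D|/k-\delta\geq|D|/2k$, and hence
\[
\frac{|D|}k\leq4k^{1-\theta}(R_B-R)^2.
\]
Since $1-\theta-\alpha<0$, Propositions \ref{prop:marks} and \ref{prop:lock} give
\begin{equation}\label{eq:nn}
p:=\beta\,\P(\tau_1\neq\tau_2,\ U)=\frac\beta k\,\E\gibbs{|D|\one_U}\leq Ck^{-c}+Ck^{1-\theta-\alpha}\leq C\delta^{c_1}
\end{equation}
for some $c_1\in(0,1)$. If $\tau_x\neq\tau_y$, then $\tau$ changes sign across some edge of the shorter arc from $x$ to $y$. With \eqref{eq:chi}, this implies
\begin{equation}\label{eq:allpairs}
\beta\,\E\gibbs{(1-\tau_x\tau_y)\one_U}\leq\min\{2p\,d(x,y),\chi\}.
\end{equation}
Finally, $1-R^2$ is the average of $(1-R_{B'}^2)+(R_{B'}-R)^2$ over the intervals $B'$ of any given length $j$. By \eqref{eq:allpairs} and Proposition \ref{prop:lock},
\[
\beta\,\E\gibbs{(1-R^2)\one_U}\leq2pj+Cj^{-\alpha}.
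\]
Choosing $j=\lceil\delta^{-c_1/2}\rceil$ finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $0<\delta\leq1/2$ and $\beta,N\geq\delta^{-C}$, with $C$ large. Define
\[
V=\begin{cases}\{|R|\geq1-\delta\},&h=0,\\ \{R\geq1-\delta\},&h>0,\end{cases}\qquad\qquad y=\beta\,\P(V^c).
\]
When $h>0$, \eqref{eq:chi} gives $\beta\P(R<0)\leq\beta\E\gibbs{1-R}\leq\chi$. In both cases, by \eqref{eq:order},
\begin{equation}\label{eq:y}
y\leq\beta\,\P(|R|<1-\delta)+\chi\leq C_1/\delta
\end{equation}
for some $C_1\geq1$. After increasing $C$, we may assume that $9C_1/\delta\leq2\beta$.

Recall that $L_x=\sum_{e\ni x}K_e$, and let
\[
Q_x=\sum_{e\ni x}v_e(1-\tau_e),\qquad\bar v=\sum_{e\ni x}v_e.
\]
Then $2\leq\bar v\leq C$ and $0\leq Q_x\leq2\bar v$. We claim that
\begin{equation}\label{eq:Q}
\beta\,\E\gibbs{Q_x\one_V}\leq C\delta^c.
\end{equation}
By \eqref{eq:allpairs} and \eqref{eq:nn}, the pairs contribute at most $C\sum_{j\geq1}j^{-\rho}\min(pj,1)\leq Cp^{\rho-1}$. If $h>0$, the remaining term is $\beta h^2\E\gibbs{(1-R)\one_V}$. It is controlled by Theorem \ref{thm:noatom}, because $1-R\leq1-R^2$ on $V$.

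The following lemma is the key step.

\begin{lem}\label{lem:field}
If $\max(8y,1)\leq\lambda\leq2\beta$, then
\[
\E\gibbs{e^{-\lambda(L_x)_+}}\leq\frac{C\delta^c}\lambda+\frac{C\beta}{\sqrt N}.
\]
\end{lem}

\begin{proof}
Write $L=L_x$ and $\phi(u)=e^{-\lambda u_+}$. Integrating by parts in all $J_e$ with $e\ni x$ gives
\begin{equation}\label{eq:ibp3}
\beta\,\E\gibbs{\phi(L)Q_x}=\E\gibbs{L\phi(L)}+\lambda\bar v\,\E\gibbs{\phi(L)\one\{L>0\}}.
\end{equation}
Reversing the spin at $x$ changes $L$ to $-L$ and multiplies the Gibbs weight by $e^{-2\beta L}$. Thus, for $f\geq0$,
\begin{equation}\label{eq:flip}
\E\gibbs{f(-L)}=\E\gibbs{e^{-2\beta L}f(L)}.
\end{equation}
Since $\lambda\leq2\beta$ and $L$ has no atom at zero, it follows that
\[
\E\gibbs{L\phi(L)}=\E\gibbs{L(e^{-\lambda L}-e^{-2\beta L})\one\{L>0\}}\geq0,\qquad
\P(L\leq0)\leq\E\gibbs{\phi(L)\one\{L>0\}}.
\]
Substituting in \eqref{eq:ibp3}, we obtain
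\begin{equation}\label{eq:soft}
\frac{\lambda\bar v}2\,\E\gibbs{\phi(L)}\leq\beta\,\E\gibbs{\phi(L)Q_x}.
\end{equation}

We split the right side according to whether $V$ occurs. The part on $V$ is at most $C\delta^c$ by \eqref{eq:Q}. For the other part, we show that $V$ is asymptotically independent of $L$. Let $\bar\phi=N^{-1}\sum_z\phi(L_z)$. As a function of $K$, it has partial derivatives bounded by $2\lambda/N$. Lemma \ref{lem:BL} therefore gives $\Var_\P\bar\phi\leq4\lambda^2\bar v/N$. The event $V$ is translation invariant, so
\[
\beta\,\E\gibbs{\phi(L)Q_x\one_{V^c}}\leq2\bar v\beta\,\E\gibbs{\bar\phi\,\one_{V^c}}\leq2\bar v\,y\,\E\gibbs{\phi(L)}+\frac{C\beta\lambda}{\sqrt N}.
\]
Since $8y\leq\lambda$, the first term on the right is at most half of the left side of \eqref{eq:soft}. Absorbing it and dividing by $\lambda$ proves the lemma.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
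By \eqref{eq:ibp1} and \eqref{eq:chi}, $\E\gibbs{L_x}\leq\chi\bar v$. By \eqref{eq:flip}, $\E\gibbs{(L_x)_-}\leq1/\beta$. Hence $\E\gibbs{(L_x)_+}\leq C$. Take $\lambda=8y+1$, which is allowed by \eqref{eq:y}. Jensen's inequality and Lemma \ref{lem:field} give
\[
e^{-C(8y+1)}\leq\E\gibbs{e^{-\lambda(L_x)_+}}\leq C\delta^c+\frac{C\beta}{\sqrt N}.
\]
For all large $N$, we conclude that $y\geq c\log(1/\delta)-C$. By \eqref{eq:y}, the same bound holds for $\beta\P(|R|\leq1-\delta)$, with a larger $C$. It passes to $\zeta_\beta$ because $[0,1-\delta]$ is closed.

For the upper bound we may assume that $\delta\leq1/4$, since otherwise \eqref{eq:order} suffices. Use \eqref{eq:order} on $\{|R|<1-\sqrt\delta\}$, and Theorem \ref{thm:noatom}, with $\sqrt\delta$ in place of $\delta$, on its complement. This gives
\[
\beta\,\P(|R|<1-\delta/2)\leq C\delta^{-1/2}+C\delta^{-1+c/2}.
\]
The set $[0,1-\delta/2)$ is relatively open and contains $[0,1-\delta]$, so the bound passes to $\zeta_\beta$.
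\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:levels}}]
Let $\delta_0=1/2$ and $\delta_{i+1}=\exp(-C_2/\delta_i)$. If $C_2$ is large enough, the lower bound of Theorem \ref{thm:main} at $\delta_{i+1}$ exceeds the upper bound at $\delta_i$ by at least $1$. Hence
\[
\beta\,\zeta_\beta\big((1-\delta_i,1-\delta_{i+1}]\big)\geq1\qquad\text{whenever }\beta\geq\delta_{i+1}^{-C}.
\]
These intervals are disjoint, and at least $\log^*\beta-C$ of them satisfy the condition on $\beta$. This proves the second claim. A vague limit $\gamma$ is locally finite by the upper bound in Theorem \ref{thm:main}. It gives mass at least $1$ to each compact interval $[1-\delta_i,1-\delta_{i+1}]$, which proves the first claim.
\end{proof}

\section{The pseudogap}

We now read Lemma \ref{lem:field} in the other direction, using an upper bound on $y$ to control the local fields.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:gap}}]
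By \eqref{eq:y}, we may take $\lambda=8C_1/\delta$ in Lemma \ref{lem:field}. Then
\[
\P(L_x\leq\delta)\leq e^{8C_1}\,\E\gibbs{e^{-\lambda(L_x)_+}}\leq C\delta^{1+c}+\frac{C\beta}{\sqrt N},
\]
which gives the first claim.

For the second, let $C_3\geq2$ be an admissible value of $C$ in Theorem \ref{thm:noatom}, and put $\delta=\beta^{-1/C_3}$. We may assume that $\beta$ is large. By \eqref{eq:order}, $\zeta_\beta((1-\delta,1])\geq1-C/(\beta\delta)\geq1/2$. Letting $N\to\infty$ in Theorem \ref{thm:noatom}, we get
\[
\frac{1-q_*}2\leq\int_{(1-\delta,1]}(1-q^2)\,d\zeta_\beta(q)\leq C\beta^{-1-c/C_3}.\qedhere
\]
\end{proof}

\appendix
\section{Tuning the dimer couplings}

We prove the two elementary lemmas used in Section \ref{sec:noatom}. The standard Gaussian density is denoted by $\varphi$.

\subsection{One coupling}\label{app:one}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:one}}]
Condition on all couplings other than $g_i$. The Gibbs probability of $\{s_i=1\}$ is $\pi(g_i-b)$, where $\pi(z)=(1+e^{-2\beta z})^{-1}$ and $b$ does not depend on $g_i$. The Gibbs measures conditioned on $s_i=\pm1$ do not depend on $g_i$ either. It is therefore enough to show, for every real $b$, that
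\begin{equation}\label{eq:calc}
\int\beta\,\pi(z)\pi(-z)\,\varphi(b+z)\,dz\leq\frac Cu\int\pi(u+z)\pi(u-z)\,\varphi(b+z)\,dz.
\end{equation}

If $|z|\geq u/2$, then $\pi(z)\pi(-z)\leq e^{-2\beta|z|}$ and $\pi(u+z)\pi(u-z)\geq\frac14e^{-2\beta(|z|-u/2)}$. The ratio of the two integrands is thus at most $4\beta e^{-\beta u}\leq4/u$.

Since $\int\beta\pi(z)\pi(-z)\,dz=1/2$, the region $|z|\leq u/2$ contributes at most $\varphi(b_0)/2$ to the left side, where $b_0$ maximizes $\varphi$ on $[b-u/2,b+u/2]$. Consider the interval of length $u/2$ that starts at $b_0$ and points toward the origin. It lies in $[b-u,b+u]$, and $\varphi\geq e^{-1/8}\varphi(b_0)$ on it. As $\pi(u+z)\pi(u-z)\geq1/4$ for $|z|\leq u$, the integral on the right of \eqref{eq:calc} is at least $cu\,\varphi(b_0)$.
\end{proof}

\subsection{Two couplings}\label{app:two}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:two}}]
Condition on all couplings other than $g=(g_i,g_j)$. For $p,q\in\{\pm1\}$, let
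\[
F_{pq}=\frac1\beta\log\sum_{s:\,(s_i,s_j)=(p,q)}e^{\beta E(s)}=F+pb+qb'+pq\,\omega.
\]
Here $F$, $\omega$, $b-g_i$ and $b'-g_j$ do not depend on $g$. Reversing the sign convention for $s_j$ if necessary, we may assume that $\omega\geq0$. Call the two values of $g$ at which $(b,b')=\pm(\omega,-\omega)$ the \emph{vertices}. At the vertex $(p\omega,-p\omega)$, the three sectors $(1,1)$, $(-1,-1)$ and $(p,-p)$ have $F_{\cdot\cdot}=F+\omega$, and the fourth has $F_{\cdot\cdot}=F-3\omega$. We call these three the sectors of the vertex.

Suppose that $A_{ij}(\eps)\cap\cG$ holds at $g$. We claim that some vertex is within $3\eps$ of $g$ in the supremum norm, and that its three sectors satisfy $F_{pq}\geq E^*-3\eps$ at $g$.

Each $F_{pq}$ exceeds the maximum of $E$ on its sector by at most $k\log2/\beta\leq\eps$. Thus all four values are at most $E^*+\eps$, and three of them, say $F_{pq}$, $F_{-p,q}$ and $F_{p,-q}$, are at least $E^*-\eps$. It follows that $|b+q\omega|\leq\eps$ and $|b'+p\omega|\leq\eps$. If $q=-p$, the claim holds for the vertex $(p\omega,-p\omega)$. If $q=p$, then
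\[
0\leq4\omega=F_{pp}+F_{-p,-p}-F_{p,-p}-F_{-p,p}\leq4\eps.
\]
In that case $F_{-p,-p}\geq E^*-3\eps$, and the claim holds for both vertices.

Call a vertex \emph{good} if it arises in this way from some $g$. Draw one Gibbs sample conditioned on each of its three sectors, independently. Each sample lies outside the set $\cL(4\eps)$ defined at $g$ with probability at most $2^ke^{-\beta\eps}\leq1/6$. Since $|W(4\eps)|\leq m_2$ at $g$, the three samples satisfy $|O|\leq m_2$ with probability at least $1/2$. Their law does not depend on $(g_i,g_j)$, so this holds for every value of these two couplings.

Within distance $1/\beta$ of a good vertex $g^*$, each of its sectors has Gibbs probability at least $c$. Place replica $3$ in the sector that is adjacent to the other two, replica $1$ in the sector that differs from it in $s_i$, and replica $2$ in the remaining one. Then $i\in O_1$ and $j\in O_2$.

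The coordinates of $g^*$ are at most $1/\eps+3\eps$ in absolute value. Hence, within distance $3\eps$ of $g^*$, the density of $g$ is comparable to $\varphi(g^*_i)\varphi(g^*_j)$. Since $1/\beta\leq\eps$, we obtain, conditionally on the other couplings,
\[
\P(i\in O_1,\ j\in O_2,\ |O|\leq m_2)\geq c\beta^{-2}\varphi(g^*_i)\varphi(g^*_j)
\]
for each good vertex, while
\[
\P(A_{ij}(\eps)\cap\cG)\leq C\eps^2\sum_{g^*\text{ good}}\varphi(g^*_i)\varphi(g^*_j).
\]
There are at most two vertices, so the lemma follows on averaging over the other couplings.
\end{proof}

\end{document}
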